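\documentclass[11pt, a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
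\newtheorem*{clm*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Polynomial bounds in the $U^4$ inverse theorem]{Polynomial bounds in the $U^4$ inverse theorem over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the polynomial inverse conjecture for the Gowers norm $U^4$ on $\F_p^n$, for every prime $p$. Namely, if $f\colon \F_p^n\to\CC$ is bounded by $1$ and $\|f\|_{U^4}\geq\delta$, where $\delta\leq\frac12$, then $f$ has correlation at least $\delta^{C}$ with a cubic phase (possibly non-classical when $p\leq 3$), where $C$ depends only on $p$. The best earlier bound was quasipolynomial.

We deduce this from a result on matrices: a matrix-valued map which respects a proportion $p^{-r}$ of additive quadruples up to rank $r$ agrees with an affine map up to rank $O(r)$ on a set of density $p^{-O(r)}$. We also obtain polynomial bounds in the structure theorem for Freiman bihomomorphisms. The proof rests on an approximate form of the coset-independence argument which Krupi\'nski and Rzepecki used to find ideals of finite index in rings.
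\end{abstract}

\maketitle

\section{Introduction}

This paper is about quantitative higher order Fourier analysis over finite fields, and about a question of linear algebra which lies behind it: must a matrix-valued map which is often additive, up to errors of small rank, be close to an affine map? We begin with the answer to that question, which is proved below as Theorem~\ref{thm:rank}. Throughout, $p$ is a fixed prime and implicit constants may depend on $p$. An \emph{additive quadruple} is a solution of $x_1-x_2-x_3+x_4=0$.

\begin{theorem}\label{thm:intro rank}
Let $A\subseteq G\coloneqq\F_p^n$, let $\varphi$ be a map from $A$ to a space of matrices over $\F_p$ (of any size), and let $r\geq 1$. Assume that at least $p^{-r}|G|^3$ additive quadruples in $A$ satisfy
\[
\rk\bigl(\varphi(x_1)-\varphi(x_2)-\varphi(x_3)+\varphi(x_4)\bigr)\leq r.
\]
Then there is an affine map $\psi$ such that $\rk(\varphi(x)-\psi(x))=O(r)$ for at least $p^{-O(r)}|G|$ elements $x\in A$.
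\end{theorem}

When no error is allowed, the corresponding statement is a form of the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT25,GGMT24}. Maps which are additive up to bounded rank were studied by Kazhdan and Ziegler \cite{KZ18}, who approximated them by homomorphisms with the help of the inverse theorem for the Gowers norms. We argue in the opposite direction.

Let us recall the background. For $f\colon G\to\CC$ put $\Delta_hf(x)\coloneqq f(x+h)\overline{f(x)}$ and
\[
\|f\|_{U^k}^{2^k}\coloneqq \E_{x,h_1,\dots,h_k}\Delta_{h_1}\cdots\Delta_{h_k}f(x).
\]
A \emph{non-classical polynomial} of degree less than $k$ is a map $P\colon G\to\R/\Z$ all of whose $k$-fold additive derivatives vanish. Write $\ee(t)\coloneqq \exp(2\pi i t)$. The inverse theorem of Bergelson, Tao and Ziegler \cite{BTZ10,TZ10,TZ12} says that if $|f|\leq 1$ and $\|f\|_{U^k}\geq\delta$, then $|\E_x f(x)\ee(-P(x))|\geq c(p,k,\delta)>0$ for some such $P$. The \emph{polynomial inverse conjecture} predicts that $c(p,k,\delta)$ can be taken to be a power of $\delta$.

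For $k=3$ the conjecture is equivalent to the polynomial Freiman--Ruzsa conjecture \cite{GT10,Lov12}, and it was proved in \cite{GGMT25,GGMT24}. For $k=4$, the first quantitative result is due to Gowers and Mili\'cevi\'c \cite{GM17}, whose bound (for $p\geq5$) is roughly doubly exponential. Tidor \cite{Tid22} treated $p=2,3$, and Kim, Li and Tidor \cite{KLT23} removed one exponential. Mili\'cevi\'c \cite{Mil24} then obtained the quasipolynomial bound $\exp(-\log^{O(1)}(2/\delta))$. He has since studied general abelian groups \cite{Mil26a} and obtained quasipolynomial bounds for all $k$ in high characteristic \cite{Mil26b}. As far as we know, the conjecture has been open for every $k\geq4$. Our main result settles the case $k=4$ (see Theorem~\ref{thm:U4}).

\begin{theorem}\label{thm:intro U4}
Let $f\colon\F_p^n\to\CC$ satisfy $|f|\leq1$ and $\|f\|_{U^4}\geq\delta$, where $0<\delta\leq\frac12$. Then there is a non-classical polynomial $P$ of degree at most $3$ such that
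\[
|\E_x f(x)\ee(-P(x))|\geq\delta^{O(1)}.
\]
If $p\geq5$, one can take $P=Q/p$ for an ordinary polynomial $Q\colon\F_p^n\to\F_p$ of degree at most $3$.
\end{theorem}

Theorem~\ref{thm:intro rank} also gives polynomial bounds in the structure theorem for Freiman bihomomorphisms, on which \cite{GM17} and \cite{Mil24} are built (see Corollary~\ref{cor:bihom}).

The idea which drives the proof comes from ring theory. Krupi\'nski and Rzepecki \cite{KR22} showed that if $H$ is an additive subgroup of finite index in a ring $R$, then $H+R\cdot H$ contains an ideal of finite index. In their key lemma \cite[Lemma 4.4]{KR22}, they consider a family of homomorphisms with kernels of bounded index, and pass to a subgroup on which the bound on these indices is least possible. There, suitable pairs of kernels are \emph{coset-independent}, since otherwise one could lower the bound again. Hence two linear conditions which can be met separately can be met together. We apply this to kernels of matrices of rank $O(r)$, with one change: we stop as soon as the codimension cannot be lowered by $\eps r$. The independence is then only approximate, but the number of steps does not depend on $r$.

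We use this twice. First, it lets us reduce the rank of the errors from $r$ to $\eps r$, while the proportion of good quadruples drops to $p^{-O_\eps(r)}$. Secondly, together with an entropy argument, it lets us raise this proportion to $p^{-r/2}$ on a subspace, while the rank grows by a factor \emph{independent of $\eps$}. So $r$ is halved at a cost $O(r)$, and these costs form a geometric series.

Several other ingredients are borrowed. The entropy argument uses the chain rule and the endgame of \cite{GGMT24}, and our notion of a spread source is modelled on the spread sets of Kelley and Meka \cite{KM23}. Separating a common core from independent parts is also the theme of the sunflower decomposition of Green, Tao and Ziegler \cite{GTZ11}. The passage from Theorem~\ref{thm:intro rank} to Theorem~\ref{thm:intro U4} follows known lines: the Cauchy--Schwarz argument of Gowers \cite{Gow01} in the form used in \cite{GTZ11}, the symmetry argument of Green and Tao \cite{GT08}, and its extension to low characteristic by Tidor \cite{Tid22}. We include the details in order to keep track of the bounds.

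\subsection*{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and lists the known results that we use. Section~\ref{sec:indep} contains the approximate versions of coset-independence. In Section~\ref{sec:rank} we reduce the rank, and in Section~\ref{sec:density} we restore the density. Theorems~\ref{thm:intro rank} and~\ref{thm:intro U4} are proved in Section~\ref{sec:main}. Section~\ref{sec:examples} shows that both bounds in Theorem~\ref{thm:intro rank} have the right order, and Section~\ref{sec:final} discusses what is missing for higher norms.

\section{Preliminaries}\label{sec:prelim}

All vector spaces are finite-dimensional over $\F_p$. Logarithms, including those in entropies, are to the base $p$. Constants in $O(\cdot)$ depend only on $p$, and those in $O_\eps(\cdot)$ only on $p$ and $\eps$. We put $\omega\coloneqq\ee(1/p)$.

We will often use two consequences of the Cauchy--Schwarz inequality. A subset of $G$ of density $\alpha$ contains at least $\alpha^4|G|^3$ additive quadruples. If $\Omega\subseteq S\times T$ has density $\alpha$, then the \emph{$4$-cycles} of $\Omega$, i.e.\ the tuples $(s_0,s_1,t_0,t_1)$ with all $(s_i,t_j)\in\Omega$, have density at least $\alpha^4$.

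For subspaces $X,Y$ of a vector space, $X\subseteq_e Y$ means that $\dim((X+Y)/Y)\leq e$. A \emph{matrix} is an element $M$ of a tensor product $W\otimes V$. Its column space $\col M\leq W$ and row space $\row M\leq V$ are the smallest subspaces with $M\in\col M\otimes\row M$. For $C\leq W$ and $R\leq V$, let $\rk_{C,R}M$ be the rank of the image of $M$ in $(W/C)\otimes(V/R)$. This is a subadditive function of $M$.

\begin{remark}\label{rem:rank}
The following hold for every matrix $M$.
\begin{enumerate}
\item If $C\subseteq_eC'$ and $R\subseteq_{e'}R'$, then $\rk_{C',R'}M\leq\rk_{C,R}M+e+e'$.
\item If $P$ and $Q$ are endomorphisms of $W$ and $V$, then $\rk_{PC,QR}((P\otimes Q)M)\leq\rk_{C,R}M$.
\item If $M\in X\otimes X'$, then $\rk_{C,R}M=\rk_{C\cap X,R\cap X'}M$.
\item $\rk_{C,R\cap R'}M\leq\rk_{C,R}M+\rk_{C,R'}M$, and similarly in the first subscript.
\end{enumerate}
\end{remark}

\begin{proof}
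For (1), compare both sides with $\rk_{C+C',R+R'}M$. For (2), note that $P$ and $Q$ induce maps of the quotients. For (3), note that $X/(C\cap X)$ embeds in $W/C$ and in $W/(C\cap X)$, and likewise for rows. For (4), embed $V/(R\cap R')$ in $V/R\oplus V/R'$.
\end{proof}

We write $\HH$ for entropy, $\II$ for mutual information, and $U_H$ for a uniform random element of a subspace $H$, independent of everything else. For independent $X,Y,Z$ we have the standard inequality (see \cite[Appendix A]{GGMT25})
\begin{equation}\label{eq:KV}
\HH(X+Y+Z)-\HH(X+Y)\leq\HH(X+Z)-\HH(X).
\end{equation}
The Ruzsa distance is $\mathrm d[X;Y]\coloneqq\HH(X'-Y')-\frac12\HH(X)-\frac12\HH(Y)$, where $X',Y'$ are independent copies of $X,Y$.

The next fact is the polynomial Freiman--Ruzsa theorem \cite[Theorems 1.1 and 1.3]{GGMT24} (see \cite{GGMT25} for $p=2$).

\begin{fact}\label{fact:PFR}
Let $G$ be a vector space.
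\begin{enumerate}
\item If $\emptyset\ne A\subseteq G$ and $|A+A|\leq K|A|$, then $A$ is covered by $(2K)^{O(1)}$ cosets of a subspace of size at most $|A|$.
\item For any $G$-valued random variables $X,Y$ there is $H\leq G$ with $\mathrm d[X;U_H]=O(\mathrm d[X;Y])$.
\end{enumerate}
\end{fact}

We need it through two well-known consequences. The \emph{defect} of a map $\varphi$ at an additive quadruple is $\varphi(x_1)-\varphi(x_2)-\varphi(x_3)+\varphi(x_4)$.

\begin{corollary}\label{cor:hom}
Let $A\subseteq G$, $\varphi\colon A\to W$ and $d\geq1$. If the defect of $\varphi$ vanishes at $p^{-d}|G|^3$ or more additive quadruples, then $\varphi$ agrees with an affine map at $p^{-O(d)}|G|$ points.
\end{corollary}

\begin{proof}
By the Balog--Szemer\'edi--Gowers theorem \cite{Gow01}, the graph of $\varphi$ has a subset of size $p^{-O(d)}|G|$ with doubling constant $p^{O(d)}$. By Fact~\ref{fact:PFR}(1), some coset of a subspace $\Lambda\leq G\times W$ with $|\Lambda|\leq|G|$ contains $p^{-O(d)}|G|$ points of the graph. These points have distinct first coordinates, so $|\Lambda\cap(0\times W)|\leq p^{O(d)}$. Thus the coset is covered by $p^{O(d)}$ graphs of affine maps.
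\end{proof}

\begin{corollary}\label{cor:endgame}
Let $Z_1+Z_2=Z_3$, and put $\iota\coloneqq\II(Z_1;Z_2)+\II(Z_1;Z_3)+\II(Z_2;Z_3)$. Let $Z^z$ denote $Z_1$ conditioned on $Z_3=z$. Then there are subspaces $H_z$ such that the expectations (over $z\sim Z_3$) of
\[
\HH(Z^z+U_{H_z})-\HH(Z^z)\quad\text{and}\quad\HH(Z^z)-\dim H_z
\]
are both at most $O(\iota)$.
\end{corollary}

\begin{proof}
The entropic Balog--Szemer\'edi--Gowers lemma \cite[Lemma A.2]{GGMT25} says that
\[
\E_z\,\mathrm d[(Z_1|Z_3=z);(Z_2|Z_3=z)]\leq3\II(Z_1;Z_2)+2\HH(Z_3)-\HH(Z_1)-\HH(Z_2).
\]
The right hand side equals $\iota$, as any two of the $Z_i$ determine the third. Fact~\ref{fact:PFR}(2) gives $H_z$ with $\E_z\,\mathrm d[Z^z;U_{H_z}]=O(\iota)$. Finally, $2\mathrm d[Z;U_H]$ is the sum of the non-negative numbers $\HH(Z+U_H)-\HH(Z)$ and $\HH(Z+U_H)-\dim H$, and the latter is at least $\HH(Z)-\dim H$.
\end{proof}

The last two facts are needed only for Theorem~\ref{thm:intro U4}. The first is the polynomial $U^3$ inverse theorem, from \cite{GGMT25} for $p=2$ and \cite{GGMT24} for odd $p$.

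\begin{fact}\label{fact:U3}
If $f\colon G\to\CC$ satisfies $|f|\leq1$ and $\|f\|_{U^3}\geq\delta$, where $0<\delta\leq\frac12$, then $|\E_xf(x)\omega^{-q(x)}|\geq\delta^{O(1)}$ for some polynomial $q\colon G\to\F_p$ of degree at most $2$.
\end{fact}

The second is due to Adiprasito, Kazhdan and Ziegler \cite{AKZ21} and to Cohen and Moshkovitz \cite{CM22}; an elementary proof for all finite fields is in \cite{Lam24}.

\begin{fact}\label{fact:slice}
Let $T$ be a trilinear form on $G$ with $\E_{a,b,c}\,\omega^{T(a,b,c)}\geq p^{-r}$, where $r\geq1$. Then $T$ has slice rank $O(r)$. In particular, $T$ vanishes on $H\times H\times H$ for some $H\leq G$ of codimension $O(r)$.
\end{fact}

\section{Coset-independence up to a small error}\label{sec:indep}

In \cite{KR22}, subgroups $H_1,H_2$ of an abelian group $K$ are called coset-independent when each coset of one meets each coset of the other, that is, when $H_1+H_2=K$. We will look for a single subspace $K$ of small codimension which is almost contained in $H_1+H_2$ for many pairs $H_1,H_2$ from given families. In terms of the annihilators $U,X,Y$ of $K,H_1,H_2$, the condition $K\subseteq_eH_1+H_2$ reads $X\cap Y\subseteq_eU$. The proof of the next lemma follows the two cases of \cite[Lemma 4.4]{KR22}.

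\begin{lemma}\label{lem:key}
Let $S,T$ be finite sets, $\Omega\subseteq S\times T$ a set of density $\alpha>0$, $m$ a positive integer, and $e>0$. Suppose that for $(s,t)\in\Omega$ we are given subspaces $J(s,t)\leq X(s)$, where $\dim X(s)\leq me$. Then there are $t_1,\dots,t_j\in T$ with $j\leq m$, and a set $\Omega'\subseteq\Omega$ of density at least $(\alpha/4)^{2^m}$ in $S\times T$, such that for every $(s,t)\in\Omega'$ all pairs $(s,t_i)$ lie in $\Omega$ and
\[
J(s,t)\subseteq_e J(s,t_1)+\dots+J(s,t_j).
\]
\end{lemma}

\begin{proof}
Put $\alpha_j\coloneqq4(\alpha/4)^{2^j}$. Take the largest $j$ for which there are $t_1,\dots,t_j\in T$ and $S_j\subseteq S$ such that:
\begin{itemize}
\item $\Omega_j\coloneqq\Omega\cap(S_j\times T)$ has density at least $\alpha_j$;
\item for $s\in S_j$, all $(s,t_i)$ lie in $\Omega$ and $\dim\sum_{i\leq j}J(s,t_i)\geq je$.
\end{itemize}
It exists, since $j=0$ qualifies and no $j>m$ does.

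\smallskip\noindent\textbf{Case 1.} At least half of the pairs $(s,t)\in\Omega_j$ satisfy $J(s,t)\subseteq_e\sum_{i\leq j}J(s,t_i)$.

Then these pairs form the required set $\Omega'$.

\smallskip\noindent\textbf{Case 2.} The set $B$ of the remaining pairs makes up more than half of $\Omega_j$.

Let $B_t\coloneqq\{s:(s,t)\in B\}$. By the Cauchy--Schwarz inequality, the average over $t\in T$ of the density of $B\cap(B_t\times T)$ is at least $(\alpha_j/2)^2=\alpha_{j+1}$. Pick $t_{j+1}$ for which this bound holds and put $S_{j+1}\coloneqq B_{t_{j+1}}$. Both conditions now hold for $j+1$, which contradicts the choice of $j$.
\end{proof}

\begin{corollary}\label{cor:key}
Let $\Omega\subseteq Z\times S\times T$ have density $\alpha$, and let $X(z,s)$ and $Y(z,t)$ be subspaces of a common space, of dimension at most $me$. Then there are subspaces $U(z)$ of dimension at most $m^2e$ such that
\[
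X(z,s)\cap Y(z,t)\subseteq_eU(z)
\]
on a subset of $\Omega$ of density at least $(\alpha/4)^{2^m}$ in $Z\times S\times T$.
\end{corollary}

\begin{proof}
For each $z$, apply Lemma~\ref{lem:key} to $J(s,t)\coloneqq X(z,s)\cap Y(z,t)$ and put $U(z)\coloneqq\sum_iY(z,t_i)$. Then average over $z$, using convexity.
\end{proof}

When $Z$ is a singleton, we get one fixed subspace $U$. For independent random subspaces no density is lost.

\begin{lemma}\label{lem:key average}
Let $H,H'$ be independent, identically distributed random subspaces of $G$ with $\E\codim H\leq d$, and let $m$ be a positive integer. Then there is a (non-random) $K\leq G$ with
\[
\codim K\leq2md\quad\text{and}\quad\E\dim\frac{K+H+H'}{H+H'}\leq\frac{2d}m.
\]
\end{lemma}

\begin{proof}
Take further independent copies $H_1,\dots,H_m$, and put $K_j\coloneqq H_1\cap\dots\cap H_j$, with $K_0\coloneqq G$. The numbers $a_j\coloneqq\E\dim((K_j+H)/H)$ are non-increasing and lie in $[0,d]$. So $a_j-a_{j+1}\leq d/m$ for some $j<m$. Since $K_{j+1}\leq H_{j+1}$,
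\[
\E\dim\frac{K_j+H+H_{j+1}}{H+H_{j+1}}\leq\E\dim\frac{K_j+H}{K_{j+1}+H}\leq\frac dm.
\]
Also, $\E\codim K_j\leq md$, and $K_j$ is independent of $(H,H_{j+1})$. Hence some value $K$ of $K_j$ satisfies $\codim K+m^2\,\E\dim((K+H+H')/(H+H'))\leq2md$.
\end{proof}

\section{Reducing the rank}\label{sec:rank}

By a \emph{partial map on $G$} we mean a map $\varphi\colon A\to W\otimes V$, where $A\subseteq G$.

\begin{definition}\label{def:conditions}
Let $\varphi$ be a partial map on $G$.
\begin{enumerate}
\item $\varphi$ is \emph{$(d,\rho)$-additive} if its defect has rank at most $\rho$ at $p^{-d}|G|^3$ or more additive quadruples in its domain.
\item $\varphi$ is \emph{$s$-affine} if there is an affine $\psi\colon G\to W\otimes V$ such that $\rk(\varphi(x)-\psi(x))\leq s$ at $p^{-s}|G|$ or more points of its domain.
\item $\varphi$ \emph{reduces at cost $c$} to a partial map $\varphi'$ (on a possibly different space) if, for every $s\geq0$, whenever $\varphi'$ is $s$-affine, $\varphi$ is $(s+c)$-affine.
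\end{enumerate}
\end{definition}

We first pass to a set on which large defects are very rare. Call $c\in(\F_p^\times)^m$ \emph{balanced} if $2\leq m\leq4p$ and $\sum_ic_i=0$.

\begin{lemma}\label{lem:purify}
Let $\varphi\colon A\to W\otimes V$ be a $(d,\rho)$-additive partial map on $G$, where $d\geq1$ and $0<\rho\leq d$. Then there is $A'\subseteq A$ with $|A'|\geq p^{-O(d)}|G|$ and the following property. Suppose that $c\in(\F_p^\times)^m$ is balanced, $L\geq0$, and $x$ is a random element of $(A')^m$ with
\[
\textstyle\sum_ic_ix_i=0\quad\text{and}\quad\HH(x)\geq(m-1)\dim G-Ld.
\]
Then $\E\rk\sum_ic_i\varphi(x_i)\leq(L+O(1))\rho$.
\end{lemma}

\begin{proof}
Write $\varphi_c(x)\coloneqq\sum_ic_i\varphi(x_i)$, and regard matrices as linear maps $V^*\to W$. Put $t\coloneqq\lceil d/\rho\rceil$ and choose $v\in(V^*)^t$ uniformly at random. For any matrix $M$, the tuple $Mv\in W^t$ vanishes with probability $p^{-t\rk M}$.

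Let $N(v)|G|^3$ be the number of additive quadruples in $A$ whose defect kills $v$. Then $N\leq1$ and $\E N\geq p^{-d-t\rho}\geq p^{-3d}$. Let $N'(v)$ be the average, over all balanced $c$, of
\[
|G|^{1-m}\sum_x p^{t\rk\varphi_c(x)},
\]
where $x$ runs over the elements of $A^m$ with $\sum_ic_ix_i=0$ and $\varphi_c(x)v=0$. Then $\E N'\leq1$. So there is $v$ with $N(v)\geq\frac12p^{-3d}(1+N'(v))$, and hence with $N(v)\geq\frac12p^{-3d}$ and $N'(v)\leq2p^{3d}$.

By Corollary~\ref{cor:hom}, the map $x\mapsto\varphi(x)v$ is affine on a set $A'\subseteq A$ of the required size. For balanced $c$, every $x\in(A')^m$ with $\sum_ic_ix_i=0$ then satisfies $\varphi_c(x)v=0$. Since there are $O(1)$ balanced tuples, Jensen's inequality gives, for $x$ as in the statement,
\[
\HH(x)+t\,\E\rk\varphi_c(x)\leq\log\sum_yp^{t\rk\varphi_c(y)}\leq(m-1)\dim G+3d+O(1),
\]
where $y$ runs over the values of $x$. As $d/t\leq\rho$ and $d\geq 1$, the conclusion follows.
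\end{proof}

\begin{proposition}\label{prop:rank}
Let $r\geq1$ and $0<\eps\leq1$. Every $(r,r)$-additive partial map on $G$ reduces at cost $O_\eps(r)$ to an $(O_\eps(r),\eps r)$-additive partial map on $G$.
\end{proposition}

\begin{proof}
Put $e\coloneqq\eps r/137$. Call a set \emph{dense} if its density is at least $p^{-O_\eps(r)}$, and a subspace \emph{small} if its dimension is $O_\eps(r)$. To apply Lemma~\ref{lem:key} or Corollary~\ref{cor:key} to small subspaces with error $e$, it is enough to take $m=O_\eps(1)$. So these results turn dense sets into dense sets and produce small subspaces. We will apply them a fixed number of times, each time replacing the current set by the subset obtained.

\begin{clm*}
Let $M,N,L,L'\colon G^2\to W\otimes V$ take values of rank $O(r)$, and suppose that
\[
M(a,b)=N(b,c)+L(a,b+c)+L'(a+b,c)
\]
on a dense set $\Omega\subseteq G^3$. Then there are matrices $\Theta(b,c)$ of rank $O(r)$ and small subspaces $W_1(a)\leq W$ and $V_1(a+b)\leq V$, depending only on the indicated arguments, such that on a dense subset of $\Omega$
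\[
\rk_{W_1(a),V_1(a+b)}\bigl(M(a,b)-\Theta(b,c)\bigr)\leq8e.
\]
\end{clm*}

\begin{proof}[Proof of the claim]
We omit the arguments of $M,N,L,L'$ when they are as above. Put
\[
J\coloneqq(\col M+\col N)\cap\col L,\qquad J'\coloneqq(\row M+\row N)\cap\row L'.
\]
Since $M-N=L+L'$, Remark~\ref{rem:rank}(3) gives $\rk_{J,J'}(M-N)=0$.

Apply Lemma~\ref{lem:key} to $J\leq\col L$, with $s=(a,b+c)$ and $t=b$. We obtain fixed elements $b_i$ such that $J\subseteq_eC(a)+C'(b+c)$, where
\[
C(a)\coloneqq\sum_i\col M(a,b_i),\qquad C'(b+c)\coloneqq\sum_i\col N(b_i,b+c-b_i).
\]
In the same way, applying the lemma to $J'\leq\row L'$ with $s=(a+b,c)$ and $t=b$, we obtain small subspaces with $J'\subseteq_eR(a+b)+R'(c)$. Thus
\begin{equation}\label{eq:four}
\rk_{C+C',R+R'}(M-N)\leq2e.
\end{equation}

It remains to get rid of $C'$ and $R'$. The space $X\coloneqq\col M+C$ depends only on $(a,b)$, and $Y\coloneqq\col N+C'$ depends only on $(b,c)$. Corollary~\ref{cor:key} with $(z,s,t)=(b,a,c)$ yields small subspaces $U(b)$ with
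\[
X\cap Y\subseteq_eU(b).
\]
A second application, with no $z$, with $s=b+c$ and $t=(a,b)$, yields a fixed small subspace $W_0$ with
\[
C'(b+c)\cap U(b)\subseteq_eW_0.
\]

Choose an endomorphism $P$ of $W$, \emph{depending only on $(b,c)$}, which is the identity on $U(b)$ and kills a complement of $C'\cap U(b)$ in $C'$. Next, let $\tilde P$ be an endomorphism which agrees with $P$ on $Y$ and is the identity on a complement of $X\cap Y$ in $X$; it may depend on all of $a,b,c$. Since $\tilde P$ is also the identity on $X\cap Y\cap U(b)$, we have $\dim(\tilde P-1)X\leq e$. Hence $\tilde PC\subseteq_eC$, while $\tilde PC'=PC'\subseteq_eW_0$. So $\tilde P(C+C')\subseteq_{2e}C+W_0$.

Repeat this for rows, with $X'\coloneqq\row M+R$ and $Y'\coloneqq\row N+R'$, and with $s=c$ in the second application. We get a fixed small $V_0\leq V$ and endomorphisms $Q,\tilde Q$ of $V$ which agree on $Y'$, such that $Q$ depends only on $(b,c)$, $\dim(\tilde Q-1)X'\leq e$, and $\tilde Q(R+R')\subseteq_{2e}R+V_0$.

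By \eqref{eq:four} and Remark~\ref{rem:rank}(1),(2),
\[
\rk_{C+W_0,R+V_0}\bigl((\tilde P\otimes\tilde Q)(M-N)\bigr)\leq6e.
\]
Now, $(\tilde P\otimes\tilde Q)M$ differs from $M$ by a matrix of rank at most $2e$, and $\Theta\coloneqq(\tilde P\otimes\tilde Q)N=(P\otimes Q)N$ depends only on $(b,c)$. So $W_1(a)\coloneqq C(a)+W_0$ and $V_1(a+b)\coloneqq R(a+b)+V_0$ are as required.
\end{proof}

\noindent\textbf{Step 1: passing to differences.}
Let $\varphi$ be $(r,r)$-additive, and take $A'$ from Lemma~\ref{lem:purify}. For each $h\in A'-A'$, choose uniformly at random a pair $y,y'\in A'$ with $y-y'=h$, and put $g(h)\coloneqq\varphi(y)-\varphi(y')$. If $x,x'\in A'$ are uniform and independent and $h=x-x'$, then $(x,x',y,y')$ is an additive quadruple of entropy $4\log|A'|-\HH(h)\geq3\dim G-O(r)$. By Lemma~\ref{lem:purify} and Markov's inequality, we can fix $g$ so that $99\%$ of the pairs $(x,x')\in(A')^2$ satisfy
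\[
\rk\bigl(\varphi(x)-\varphi(x')-g(x-x')\bigr)=O(r).
\]
Call these pairs \emph{good}. Restrict $g$ to the set of those $h$ which are differences of at least $|A'|^2/(100|G|)$ good pairs. Then $98\%$ of all pairs are good and have their difference in the domain of $g$.

The map $\varphi$ reduces to $g$ at cost $O(r)$. Indeed, if $g$ is $s$-affine, as witnessed by $\psi$, then $\rk(\varphi(x)-\varphi(x')-\psi(x-x'))\leq s+O(r)$ for $p^{-s-O(r)}|G|^2$ pairs, and it suffices to fix $x'$.

For at least half of the tuples $(x_0,\dots,x_3)\in(A')^4$, all six pairs $(x_j,x_i)$ with $i<j$ are good and have their difference in the domain of $g$. Put $a\coloneqq x_1-x_0$, $b\coloneqq x_2-x_1$, $c\coloneqq x_3-x_2$, and write $E(a,b)\coloneqq g(a+b)-g(a)-g(b)$. We get a dense set of triples $(a,b,c)$ for which all four terms of the identity
\begin{equation}\label{eq:cocycle}
E(a,b)=E(b,c)+E(a,b+c)-E(a+b,c)
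\end{equation}
are defined and have rank $O(r)$. Set $E\coloneqq0$ at the pairs which do not occur in this way.

\smallskip\noindent\textbf{Step 2: correcting $g$.}
Apply the claim to \eqref{eq:cocycle}. On the resulting dense set, apply it once more in the variables $(a',b',c)\coloneqq(-a,a+b,c)$. This is allowed, since $E(a+b,c)$ is a function of $(b',c)$, $E(a,b+c)$ is a function of $(a',b'+c)$, and $E(b,c)$ is a function of $(a'+b',c)$. Then fix a suitable value of $c$. We obtain matrices $\Theta(b),\Theta'(a+b)$ of rank $O(r)$ and small subspaces such that, for a dense set of pairs $(a,b)$,
\begin{align*}
\rk_{W_1(a),V_1(a+b)}\bigl(E(a,b)-\Theta(b)\bigr)&\leq8e,\\
\rk_{W_2(a),V_2(b)}\bigl(E(a,b)-\Theta'(a+b)\bigr)&\leq8e.
\end{align*}
Put $W(a)\coloneqq W_1(a)+W_2(a)$, $F\coloneqq g-\Theta'$ and $g'\coloneqq g+\Theta$. Consider
\[
Z\coloneqq F(a+b)-g(a)-g'(b)=E(a,b)-\Theta(b)-\Theta'(a+b).
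\]
We have $\rk_{W(a),X}Z\leq8e$ and $\rk_{W(a),Y}Z\leq8e$, where now $X\coloneqq V_1(a+b)+\row\Theta'(a+b)$ and $Y\coloneqq V_2(b)+\row\Theta(b)$. By Corollary~\ref{cor:key} with $s=a+b$ and $t=b$, we may assume that $X\cap Y\subseteq_eV_*$ for a fixed small $V_*$. So by Remark~\ref{rem:rank}(1),(4), on a dense set $\Omega_1\subseteq G^2$,
\begin{equation}\label{eq:one sided}
\rk_{W(a),V_*}\bigl(F(a+b)-g(a)-g'(b)\bigr)\leq17e.
\end{equation}

\smallskip\noindent\textbf{Step 3: using commutativity.}
By the Cauchy--Schwarz inequality, the triples $(w,a,a')$ such that $(a,w-a)$ and $(a',w-a')$ both lie in $\Omega_1$ form a dense set. Substitute $w=t+a+a'$ and fix a suitable $t$. We get a dense set of pairs $(a,a')$ with $(a,t+a')\in\Omega_1$ and $(a',t+a)\in\Omega_1$. For a $4$-cycle $(a_0,a_1,a_0',a_1')$ of this set, put
\[
\Sigma\coloneqq\sum_{i,j\in\{0,1\}}(-1)^{i+j}F(t+a_i+a_j').
\]
Take the alternating sum of the matrices in \eqref{eq:one sided} over the pairs $(a_i,t+a_j')$, and then over the pairs $(a_j',t+a_i)$. In both sums the terms $g$ and $g'$ cancel, so
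\[
\rk_{W(a_0)+W(a_1),V_*}\Sigma\leq68e\quad\text{and}\quad\rk_{W(a_0')+W(a_1'),V_*}\Sigma\leq68e.
\]
By Corollary~\ref{cor:key} with $s=(a_0,a_1)$ and $t=(a_0',a_1')$, and by Remark~\ref{rem:rank}(1),(4), there is a fixed small $W_*$ such that $\rk_{W_*,V_*}\Sigma\leq137e=\eps r$ for a dense set of $4$-cycles.

Let $P_*$ and $Q_*$ be projections of $W$ and $V$ with kernels $W_*$ and $V_*$, and put $\varphi'\coloneqq(P_*\otimes Q_*)F$ on the domain of $g$. The four points $t+a_i+a_j'$ form an additive quadruple in this domain, and each quadruple comes from at most $|G|$ cycles. Hence $\varphi'$ is $(O_\eps(r),\eps r)$-additive. Finally, $\rk(\varphi'(h)-g(h))=O_\eps(r)$ for all $h$, so $g$ reduces to $\varphi'$ at cost $O_\eps(r)$.
\end{proof}

\section{Restoring the density}\label{sec:density}

Proposition~\ref{prop:rank} raises the density to a large power, so iterating it alone does not give linear bounds. One could make up for this loss using the polynomial Bogolyubov conjecture, which is open (see \cite{San12}, and \cite{Fei26,HKL26} for recent progress). We prove a weaker statement, Corollary~\ref{cor:Bog}, which is enough. What matters in it is that the number of summands does not depend on $\eps$.

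A \emph{source} in $G$ is a $G$-valued random variable $X$ together with a finitely valued random variable $\xi$, its \emph{side information}. Its \emph{deficit} is
\[
\DD(X)\coloneqq\dim G-\HH(X\,|\,\xi).
\]
It is \emph{homogeneous} if $\F_p^\times$ acts on the range of $\xi$ so that $(\lambda X,\lamb\xi)$ is distributed as $(X,\xi)$ for every $\lambda$. Independent copies $X_1,X_2,\dots$ come with their own side information. From now until Corollary~\ref{cor:Bog}, all entropies are tacitly conditioned on the side information of the copies involved. We use four constructions, each of which preserves homogeneity.
\begin{itemize}
\item $X^{+k}\coloneqq X_1+\dots+X_k$.
\item For $k\geq2$, $F_k(X)$ is $X_1$ with $X_1+\dots+X_k$ added to the side information.
\item For $H\leq G$, $X/H$ is the image of $X$ in $G/H$.
\item $X_H$ is the image of $X$ under a linear projection $G\to H$, with the coset $X+H$ added to the side information. It is a source in $H$.
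\end{itemize}
Adding side information cannot decrease $\DD(X)$, $\DD(X/H)$ or $\DD(X_H)$. Adding an independent summand cannot increase $\DD(X)$ or $\DD(X/H)$. In particular, $\DD((X^{+k})_H)\leq\DD((X_H)^{+k})$. The chain rule gives, for $K\leq H\leq G$,
\begin{gather}
\DD(X)-\DD(X/H)=\DD(X_H)=\HH(X+U_H)-\HH(X),\label{eq:split}\\
\DD(X/K)=\DD(X/H)+\DD(X_H/K),\label{eq:tower}\\
\DD(X^{+k})+\DD(F_2(X))+\dots+\DD(F_k(X))=k\DD(X).\label{eq:conserve}
\end{gather}

\begin{definition}
A source $X$ is \emph{$\eta$-spread} if $\DD(X/H)\leq\eta\codim H$ for all $H\leq G$. It is \emph{strongly $\eta$-spread} if $F_2(X)$ is $\eta$-spread.
\end{definition}

\begin{remark}\label{rem:spread}
Let $X$ be a source and $\eta>0$.
\begin{enumerate}
\item There is $H$ with $\codim H\leq\DD(X)/\eta$ such that $X_H$ is $\eta$-spread.
\item There is $H$ with $\codim H\leq2\DD(X)/\eta$ such that $X_H$ is strongly $\eta$-spread.
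\item If $X$ is strongly $\eta$-spread, then so is every $X^{+k}$, and $X$ and all $F_k(X)$ are $\eta$-spread.
\end{enumerate}
\end{remark}

\begin{proof}
(1) Take $H$ maximizing $\DD(X/H)-\eta\codim H$, and use \eqref{eq:tower}.

(2) Apply (1) to $F_2(X)$, whose deficit is at most $2\DD(X)$. The sources $F_2(X)_H$ and $F_2(X_H)$ coincide, up to relabelling the side information.

(3) After adding suitable $X_i$ and sums of them to the side information, each of $F_2(X^{+k})$, $X$ and $F_k(X)$ becomes $F_2(X)$, up to a known translation and independent side information.
\end{proof}

\begin{proposition}\label{prop:mix}
For every $\eps>0$ there is $\eta>0$ such that every homogeneous $\eta$-spread source $X$ (in any $G$) satisfies $\DD(X^{+p})\leq\eps\DD(X)$.
\end{proposition}

\begin{proof}
Let $\beta(\eta)\in[0,1]$ be the least number such that $\DD(X^{+p})\leq\beta(\eta)\DD(X)$ for all homogeneous $\eta$-spread sources in all spaces. It is non-decreasing in $\eta$. Suppose for a contradiction that $\beta\coloneqq\inf_{\eta>0}\beta(\eta)>0$. Take $0<\eps<\beta/3$, and then $\eta\leq\eps^2$ with $\beta(\eta)\leq\beta+\eps$. Thus
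\[
\sigma(Y)\coloneqq(\beta+\eps)\DD(Y)-\DD(Y^{+p})\geq0
\]
for every homogeneous $\eta$-spread source $Y$.

There is a homogeneous $\eps\eta$-spread source $X'$ with $d\coloneqq\DD(X')>0$ and $\DD((X')^{+p})\geq(\beta-\eps)d$. By Remark~\ref{rem:spread}(2), $X\coloneqq X'_H$ is strongly $\eta$-spread for some $H$ of codimension at most $2d/\eta$. We have $\DD(X)\leq d$. Since $(X')^{+p}$ is $\eps\eta$-spread, \eqref{eq:split} gives
\begin{equation}\label{eq:extremal}
\DD(X^{+p})\geq\DD((X')^{+p})-\eps\eta\codim H\geq(\beta-3\eps)d.
\end{equation}
Hence $\sigma(X)\leq4\eps d$. From now on we work in the space in which $X$ takes its values.

\begin{clm*}
Let $Y$ be homogeneous and strongly $\eta$-spread, and let $(Y_{ij})_{0\leq i,j<p}$ be independent copies of $Y$. Let $R$ be the tuple of row sums, $C$ the tuple of column sums, and $S$ the total sum of this array. Then
\[
\II(C;R\,|\,S)+\sigma(Y^{+p})\leq p\,\sigma(Y).
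\]
\end{clm*}

\begin{proof}[Proof of the claim]
Since $S$ is determined by each of $C$ and $R$,
\[
\II(C;R\,|\,S)=p\HH(Y^{+p})-\HH(Y^{+p^2})-\sum_{j=0}^{p-2}\HH(C_j\,|\,R,C_0,\dots,C_{j-1}).
\]
Conditioning the $j$-th term of the sum on all $Y_{il}$ with $l<j$ shows that it is at least $\HH(F_{p-j}(Y)^{+p})$. By Remark~\ref{rem:spread}(3) and \eqref{eq:conserve}, we get
\begin{align*}
\II(C;R\,|\,S)&\leq\DD(Y^{+p^2})-p\DD(Y^{+p})+\sum_{k=2}^p\DD(F_k(Y)^{+p})\\
&\leq\DD(Y^{+p^2})-p\DD(Y^{+p})+(\beta+\eps)\bigl(p\DD(Y)-\DD(Y^{+p})\bigr).
\end{align*}
The last expression equals $p\,\sigma(Y)-\sigma(Y^{+p})$.
\end{proof}

Applying the claim to $X$ and to $X^{+p}$, we see that $\sigma(X^{+p})$ and $\sigma(X^{+p^2})$ are $O(\eps d)$. Together with \eqref{eq:extremal}, this gives
\begin{equation}\label{eq:lower}
\DD(X^{+p^3})\geq\beta^3d-O(\eps d).
\end{equation}

We now bound the same deficit from above. For an array $(X_{ij})_{i,j\in\F_p}$ of independent copies of $X$, with total sum $S$, put
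\[
Z_1\coloneqq\sum_{i,j}iX_{ij},\qquad Z_2\coloneqq\sum_{i,j}jX_{ij},\qquad Z_3\coloneqq\sum_{i,j}(i+j)X_{ij}.
\]
Here $Z_1$ is a function of the row sums and $Z_2$ of the column sums, so the claim yields $\II(Z_1;Z_2|S)=O(\eps d)$. The same holds for the other two pairs, because any two of $i,j,i+j$ can serve as coordinates of the array.

Let $Z\coloneqq Z_1$, and let $\zeta$ consist of $S$, $Z_3$ and the side information of the array. Write $Z^\zeta$ for $Z$ conditioned on $\zeta$. Corollary~\ref{cor:endgame}, applied for each value of $S$ and of the side information, gives subspaces $H_\zeta$ with
\begin{equation}\label{eq:cosets}
\E\bigl(\HH(Z^\zeta+U_{H_\zeta})-\HH(Z^\zeta)\bigr)=O(\eps d),\qquad\E\codim H_\zeta=O(d).
\end{equation}
For the second estimate, note that the functions $i$, $i+j$, $1$ on $\F_p^2$ are linearly independent. So $(Z_1,Z_3,S)$ is the image of the array under a surjective linear map, and the average deficit of $Z^\zeta$ is at most $p^2d$.

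Let $(Z',\zeta')$ be an independent copy of $(Z,\zeta)$. Lemma~\ref{lem:key average} with $m=\lceil1/\eps\rceil$ gives a subspace $K$ with
\[
\codim K=O(d/\eps),\qquad\E\dim\frac{K+H_\zeta+H_{\zeta'}}{H_\zeta+H_{\zeta'}}=O(\eps d).
\]
Condition on $\zeta,\zeta'$. By \eqref{eq:KV} and \eqref{eq:cosets}, adding $U_{H_\zeta}+U_{H_{\zeta'}}$ to $Z+Z'$ raises its entropy by $O(\eps d)$ on average. By the choice of $K$, adding $U_K$ after that raises it by a further $O(\eps d)$. Hence adding $U_K$ alone raises it by $O(\eps d)$. By \eqref{eq:split}, $\DD((Z+Z')_K)=O(\eps d)$ when $\zeta,\zeta'$ are included in the side information, and so also when they are not.

By homogeneity, $Z+Z'$ is distributed as $X^{+2p(p-1)}$, up to relabelling the side information and discarding an irrelevant part of it. In particular, it is $\eta$-spread. Since $2p(p-1)\leq p^3$ and $\eta\leq\eps^2$,
\[
\DD(X^{+p^3})\leq\DD(Z+Z')\leq\eta\codim K+O(\eps d)=O(\eps d).
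\]
By \eqref{eq:lower}, $\beta^3=O(\eps)$. This is a contradiction for small $\eps$.
\end{proof}

\begin{corollary}\label{cor:Bog}
Let $\eps>0$, let $A\subseteq G$ have density at least $p^{-d}$, and let $a_1,\dots,a_p$ be independent uniform elements of $A$. Then there are $\lambda_1,\dots,\lambda_p\in\F_p^\times$ and $H\leq G$ of codimension $O_\eps(d)$ such that $S\coloneqq\sum_i\lambda_ia_i$ satisfies
\[
\HH(S\,|\,S+H)\geq\dim H-\eps d.
\]
\end{corollary}

\begin{proof}
Let $X\coloneqq\lambda a_1$, where $\lambda\in\F_p^\times$ is uniform and is the side information. This source is homogeneous and $\DD(X)\leq d$. Take $\eta$ from Proposition~\ref{prop:mix} and $H$ from Remark~\ref{rem:spread}(1). Then $\DD((X^{+p})_H)\leq\DD((X_H)^{+p})\leq\eps d$. It remains to fix a suitable value of the side information.
\end{proof}

\begin{proposition}\label{prop:density}
There is $C_1\geq1$, depending only on $p$, with the following property. Let $0<\eps\leq1$, $d\geq1$ and $0<\rho\leq d$. Then every $(d,\rho)$-additive partial map on $G$ reduces at cost $O_\eps(d)$ to an $(\eps d+36,C_1\rho)$-additive partial map on a subspace of $G$.
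\end{proposition}

\begin{proof}
Given such a map $\varphi$, take $A'$ from Lemma~\ref{lem:purify}. Apply Corollary~\ref{cor:Bog} to $A'$ to get $\lambda_i$, $S$ and $H$ with $\codim H=O_\eps(d)$ and $\HH(S\,|\,S+H)\geq\dim H-\eps d/32$. Put
\[
\theta\coloneqq p^{-2(\eps d/32+1)},\qquad B_0\coloneqq\{x\in G:\PP(S=x)\geq1/(4|G|)\}.
\]
Let $\Gamma$ be the union of the cosets of $H$ in which $B_0$ has relative density at least $\theta$, and put $B\coloneqq B_0\cap\Gamma$.

For a coset $u$ outside $\Gamma$ we have $\HH(S\,|\,S\in u)\leq\dim H+1-\PP(S\in B_0\,|\,S\in u)\log(1/\theta)$. Averaging over cosets gives $\PP(S\in B_0\setminus\Gamma)\leq\frac12$. Since $\PP(S\in B_0)\geq\frac34$ and $\PP(S=x)\leq1/|A'|$ for all $x$, it follows that $|B|\geq|A'|/4$. So $B$ contains $p^{-O(d)}|G|^3$ additive quadruples.

Moreover, $B$ contains at least $\theta^4$ times as many additive quadruples as $\Gamma$ does. Indeed, averaging $1_B$ over the cosets of $H$ does not increase its $U^2$ norm, and the resulting function is at least $\theta1_\Gamma$.

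A \emph{representation} of $x\in B$ is a tuple $y\in(A')^p$ with $\sum_i\lambda_iy_i=x$. Its \emph{value} is $\sum_i\lambda_i\varphi(y_i)$. Each $x\in B$ has at least $p^{-O(d)}|G|^{p-1}$ representations. Independently for all $x\in B$ and $j\in\{1,2,3,4\}$, let $\varphi_j(x)$ be the value of a uniformly chosen representation of $x$. Let $\gamma(x)$ be the average, over all representations of $x$, of the rank of the difference between $\varphi_1(x)$ and the value of the representation.

Let $(x_1,\dots,x_4)$ be a uniform additive quadruple in $B$. The four representations which define the $\varphi_j(x_j)$ have joint entropy at least $(4p-1)\dim G-O(d)$. Two independently chosen representations of $x_1$ have joint entropy at least $(2p-1)\dim G-O(d)$. These constants do not depend on $\eps$. So Lemma~\ref{lem:purify}, for the balanced tuples $(\lambda,-\lambda,-\lambda,\lambda)$ and $(\lambda,-\lambda)$, gives
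\[
\E\Bigl(\rk\bigl(\varphi_1(x_1)-\varphi_2(x_2)-\varphi_3(x_3)+\varphi_4(x_4)\bigr)+\gamma(x_1)\Bigr)=O(\rho).
\]
Fix the maps $\varphi_j$ so that, for at least half of the quadruples in $B$, both summands are at most $C\rho$, where $C\geq 1$ depends only on $p$. By the comparison with $\Gamma$, there are cosets $u_1,\dots,u_4$ of $H$ such that $u_1\times\dots\times u_4$ contains at least $\frac12\theta^4|H|^3$ of these quadruples.

Fix $x_4$ so that the corresponding pairs $(x_2,x_3)$ have density at least $\frac12\theta^4$ in $u_2\times u_3$. For each $4$-cycle of this set, the four points $x_1=x_2+x_3-x_4$ form an additive quadruple in
\[
B'\coloneqq\{x\in B\cap u_1:\gamma(x)\leq C\rho\}
\]
at which the defect of $\varphi_1$ has rank at most $4C\rho$. Each quadruple comes from at most $|H|$ cycles, and $(\frac12\theta^4)^4\geq p^{-\eps d-36}$. Thus, translating $\varphi_1|_{B'}$ into $H$, we get an $(\eps d+36,4C\rho)$-additive partial map $\varphi'$ on $H$.

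Suppose that $\varphi'$ is $s$-affine. Then there is an affine $\psi$ on $G$ with $\rk(\varphi_1(x)-\psi(x))\leq s$ for at least $p^{-s}|H|$ points $x\in B'$. For each of them, at least half of its representations have a value within rank $2C\rho$ of $\varphi_1(x)$. So
\[
\rk\Bigl(\sum_i\lambda_i\varphi(y_i)-\psi\Bigl(\sum_i\lambda_iy_i\Bigr)\Bigr)\leq s+2C\rho
\]
for at least $p^{-s-O_\eps(d)}|G|^p$ tuples $y\in(A')^p$. Fixing $y_2,\dots,y_p$ and dividing by $\lambda_1$, we conclude that $\varphi$ is $(s+O_\eps(d))$-affine.
\end{proof}

\section{Main results}\label{sec:main}

We can now prove Theorem~\ref{thm:intro rank}, which in the terminology of Definition~\ref{def:conditions} reads as follows.

\begin{theorem}\label{thm:rank}
For $r\geq1$, every $(r,r)$-additive partial map is $O(r)$-affine.
\end{theorem}

\begin{proof}
Suppose first that $r\geq144$. Proposition~\ref{prop:rank} with $\eps=1/(2C_1)$ reduces our map to a $(C_2r,r/(2C_1))$-additive one, where $C_2\geq1$ depends only on $p$. Proposition~\ref{prop:density} with $\eps=1/(4C_2)$ reduces this in turn to an $(r/4+36,r/2)$-additive map, which is $(r/2,r/2)$-additive. Both reductions have cost $O(r)$.

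Iterating, we reach a $(144,144)$-additive map at total cost $O(r+r/2+\cdots)=O(r)$; if $r<144$, we have such a map from the start. By Proposition~\ref{prop:rank} with $\eps=1/145$, it reduces at cost $O(1)$ to an $(O(1),0)$-additive map, because ranks are integers. The last map is $O(1)$-affine by Corollary~\ref{cor:hom}.
\end{proof}

A map $\Phi$ defined on a subset of $G\times G'$ is a \emph{Freiman bihomomorphism} if each of the maps $\Phi(x,\cdot)$ and $\Phi(\cdot,y)$ has defect zero at all additive quadruples in its domain.

\begin{corollary}\label{cor:bihom}
Let $A\subseteq G\times G'$ have density at least $\alpha$, where $0<\alpha\leq\frac12$, and let $\Phi\colon A\to W$ be a Freiman bihomomorphism. Then $\Phi$ agrees with a biaffine map $G\times G'\to W$ on a set of density $\alpha^{O(1)}$.
\end{corollary}

\begin{proof}
Call a set \emph{large} if it has density at least $\alpha^{O(1)}$. By Corollary~\ref{cor:hom}, for a large set of $x$ there is an affine map $\varphi(x)\colon G'\to W$ which agrees with $\Phi(x,\cdot)$ on a large set $A_x$. Regard $\varphi(x)$ as a matrix, i.e.\ as a linear map on $G'\oplus\F_p$. Counting quadruples separately for each $y\in G'$, we see that $A_{x_1}\cap\dots\cap A_{x_4}$ is large for $\alpha^{O(1)}|G|^3$ additive quadruples. The defect of $\varphi$ at such a quadruple vanishes on this intersection, so it has rank $O(\log(1/\alpha))$.

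By Theorem~\ref{thm:rank}, there is an affine $\psi$ such that, for a large set of $x$, the map $\varphi(x)-\psi(x)$ takes at most $\alpha^{-O(1)}$ values. For these $x$, it takes some value $w(x)$ on a large set $A_x'\subseteq A_x$. Some $y_0$ belongs to $A_x'$ for a large set of $x$, and on this set $w(x)=\Phi(x,y_0)-\psi(x)(y_0)$ has defect zero at all quadruples. By Corollary~\ref{cor:hom}, $w$ agrees with an affine map $w'$ on a large set. For $x$ in that set and $y\in A_x'$, we have $\Phi(x,y)=\psi(x)(y)+w'(x)$.
\end{proof}

We turn to Theorem~\ref{thm:intro U4}. Call a complex function \emph{bounded} if its modulus is at most $1$. For a trilinear form $T$ and $H\leq G$, put
\[
\Lambda_H(f,T)\coloneqq\E_{x,a,b,c\in H}\,\Delta_a\Delta_b\Delta_cf(x)\,\omega^{-T(a,b,c)}.
\]
The next three lemmas are known in substance (cf.\ \cite{GT08,TZ12,Tid22}).

\begin{lemma}\label{lem:box}
Let $f$ and $u$ be bounded, let $T$ be trilinear, and let $H\leq G$. If
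\[
|\E_{x,a,b,c\in G}\,\Delta_a\Delta_b\Delta_cf(x)\,\omega^{-T(a,b,c)}u(b,c)|\geq\eta,
\]
then $\Lambda_H(f',T)\geq\eta^8$ for some translate $f'$ of $f$.
\end{lemma}

\begin{proof}
Fix $x$ and the $H$-cosets of $a,b,c$ so that the average still has modulus at least $\eta$. After translating the variables into $H$, we are averaging $f'(a+b+c)\omega^{-T(a,b,c)}$ times bounded functions, each of which omits one of $a,b,c$. Three applications of the Cauchy--Schwarz inequality, one in each variable, remove these functions and leave $\Lambda_H(f',T)\geq\eta^8$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
For bounded $g$ and a bilinear form $B$ with transpose $B^{\top}$,
\[
|\E_{x,a,b}\,\Delta_a\Delta_bg(x)\,\omega^{B(a,b)}|^4\leq p^{-\rk(B-B^\top)}.
\]
\end{lemma}

\begin{proof}
Let $\eta$ be the modulus of the average. Fixing $x$, we get $\eta\leq|\E_{a,s}u(a)u'(s-a)u''(s)\omega^{B(a,s-a)}|$ with bounded $u,u',u''$. Apply the Cauchy--Schwarz inequality to remove $u''$, which duplicates $a$ into $a,a'$. Then substitute $s=t+a+a'$ and fix $t$. This gives
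\[
\eta^2\leq|\E_{a,a'}v(a)v'(a')\omega^{B(a,a')-B(a',a)}|
\]
with bounded $v,v'$. By the Cauchy--Schwarz inequality once more, the square of the right hand side is at most $p^{-\rk(B-B^\top)}$.
\end{proof}

Write $\partial_hP(x)\coloneqq P(x+h)-P(x)$.

\begin{lemma}\label{lem:integrate}
Let $T$ be a symmetric trilinear form on $\F_p^n$. If $p=2$, assume also that $T(a,a,b)=T(a,b,b)$ for all $a,b$. Then there is $P\colon\F_p^n\to\R/\Z$ with $\partial_a\partial_b\partial_cP=T(a,b,c)/p$ for all $a,b,c$. If $p\geq5$, one can take $P=Q/p$ for an ordinary cubic $Q$.
\end{lemma}

\begin{proof}
Let $T_{ijk}$ be the values of $T$ on basis vectors. It suffices to treat a spanning set of forms. Below, $i,j,k$ are distinct, and $|x_i|\in\{0,\dots,p-1\}$ represents $x_i$. Up to a non-zero scalar and the order of indices, the form whose only non-zero value is
\begin{itemize}
\item $T_{ijk}$ comes from $x_ix_jx_k/p$;
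\item $T_{iij}$ comes from $x_i^2x_j/p$, if $p$ is odd;
\item $T_{iij}=T_{ijj}$ comes from $|x_i||x_j|/4$, if $p=2$;
\item $T_{iii}$ comes from $x_i^3/p$ if $p\geq5$, from $|x_i|/9$ if $p=3$, and from $|x_i|/8$ if $p=2$.
\end{itemize}
In each case, the third derivatives along basis vectors are the stated constants. Hence all fourth derivatives vanish, and so the third derivative is trilinear and is determined by these constants.
\end{proof}

\begin{theorem}\label{thm:U4}
Let $f\colon G\to\CC$ be bounded, with $\|f\|_{U^4}\geq\delta$, where $0<\delta\leq\frac12$. Then $|\E_xf(x)\ee(-P(x))|\geq\delta^{O(1)}$ for some non-classical polynomial $P$ of degree at most $3$. If $p\geq5$, one can take $P=Q/p$ for an ordinary polynomial $Q$ of degree at most $3$.
\end{theorem}

\begin{proof}
Put $r\coloneqq1+\log(1/\delta)$. Call a number \emph{large} if its modulus is at least $\delta^{O(1)}$, and call a set large if its density is large.

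\smallskip\noindent\textbf{Step 1: a matrix-valued map.}
Since $\|f\|_{U^4}^{16}=\E_h\|\Delta_hf\|_{U^3}^8$, Fact~\ref{fact:U3} gives a large $A\subseteq G$ and, for $h\in A$, quadratic polynomials $q_h$ such that the mean of $u_h\coloneqq\Delta_hf\cdot\omega^{-q_h}$ is large. Let $\varphi(h)$ be the bilinear form $(a,b)\mapsto\partial_a\partial_bq_h$.

For $h\in A$, let $\chi_h$ be $\omega^{-q_h}$ times a constant of modulus $1$, chosen to make $\E_x\Delta_hf(x)\chi_h(x)$ positive. Put $\chi_h\coloneqq0$ for $h\notin A$. Then $\E_{x,y}f(y)\overline{f(x)}\chi_{y-x}(x)$ is large. By two applications of the Cauchy--Schwarz inequality, so is
\[
\E_{x,x',y,y'}\,\chi_{y-x}(x)\overline{\chi_{y'-x}(x)}\,\overline{\chi_{y-x'}(x')}\chi_{y'-x'}(x').
\]
The four subscripts form an additive quadruple $(h_1,\dots,h_4)$, and $x'=x+h_1-h_3$. So for $\delta^{O(1)}|G|^3$ additive quadruples in $A$, the mean of $\omega^q$ is large, where
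\[
q(x)\coloneqq q_{h_1}(x)-q_{h_2}(x)-q_{h_3}(x+h_1-h_3)+q_{h_4}(x+h_1-h_3).
\]
The bilinear form $B(a,b)\coloneqq\partial_a\partial_bq$ is the defect of $\varphi$ at this quadruple, and $|\E\,\omega^q|^2\leq p^{-\rk B}$. Thus $\varphi$ is $(O(r),O(r))$-additive.

\smallskip\noindent\textbf{Step 2: a trilinear form.}
By Theorem~\ref{thm:rank}, there are a trilinear form $T$, a bilinear form $M$ and a large $A_1\subseteq A$ such that $L_h\coloneqq\varphi(h)-T(h,\cdot,\cdot)-M$ has rank $O(r)$ for $h\in A_1$. For all $h,a\in G$, the number
\[
\tau(h,a)\coloneqq\E_{x,b}\,\Delta_h\Delta_a\Delta_bf(x)\,\omega^{-T(h,a,b)-M(a,b)}
\]
is non-negative, being the squared modulus of a Fourier coefficient of $\Delta_h\Delta_af$. If $h\in A_1$ and $a\in K_h\coloneqq\{a:L_h(a,\cdot)=0\}$, then $\tau(h,a)=|\E_x\Delta_au_h(x)|^2$. Hence
\[
\E_{a\in K_h}\tau(h,a)\geq\bigl(\E_x|\E_{a\in K_h}u_h(x+a)|^2\bigr)^2\geq|\E_xu_h(x)|^4.
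\]
As $\codim K_h=O(r)$, it follows that $\E_{h,a}\tau(h,a)$ is large. By Lemma~\ref{lem:box}, so is $\Lambda_G(f,T)$.

\smallskip\noindent\textbf{Step 3: symmetry.}
Put $T'(a,b,c)\coloneqq T(a,b,c)-T(b,a,c)$. Applying Lemma~\ref{lem:symmetry} to $\Delta_cf$ for each $c$, we get
\[
\E_{a,b,c}\,\omega^{T'(a,b,c)}=\E_c\,p^{-\rk T'(\cdot,\cdot,c)}\geq\Lambda_G(f,T)^4.
\]
The same holds for the transposition of $b$ and $c$. By Fact~\ref{fact:slice}, $T$ is symmetric on a subspace $H$ of codimension $O(r)$. By Lemma~\ref{lem:box}, after translating $f$ we may assume that $\Lambda_H(f,T)$ is large.

Suppose that $p=2$. Then $B(a,b)\coloneqq T(a,a,b)$ is bilinear on $H$. For $g_s(x)\coloneqq\overline{f(x)f(x+s)}$ we have $\Delta_a\Delta_{a+s}f=\Delta_ag_s$. Substituting $c=a+s$, we find $s\in H$ for which
\[
\E_{x,a,b\in H}\,\Delta_a\Delta_bg_s(x)(-1)^{B(a,b)+T(a,b,s)}
\]
is large. As $T(\cdot,\cdot,s)$ is symmetric, Lemma~\ref{lem:symmetry} gives $\rk(B-B^\top)=O(r)$. Replace $H$ by the kernel of $B-B^\top$ and use Lemma~\ref{lem:box} again. Then $T(a,a,b)=T(a,b,b)$ on $H$, and $\Lambda_H(f,T)$ is still large.

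\smallskip\noindent\textbf{Step 4: integration.}
For any $p$, Lemma~\ref{lem:integrate} now gives a polynomial $P_0$ of degree at most $3$ on $H$ with $\|f\ee(-P_0)\|_{U^3(H)}^8=\Lambda_H(f,T)$. By Fact~\ref{fact:U3}, $\E_{x\in H}f(x)\ee(-P_1(x))$ is large, where $P_1=P_0+q/p$ for some quadratic $q$. Extend $P_1$ to $G$ by means of a linear projection onto $H$. Since $\codim H=O(r)$, the mean of $1_Hf\ee(-P_1)$ over $G$ is large. Finally, $1_H$ is an average of characters, so $P\coloneqq P_1+\ell/p$ is as required for some linear form $\ell$.
\end{proof}

\section{Examples}\label{sec:examples}

Neither occurrence of $O(r)$ in Theorem~\ref{thm:intro rank} can be replaced by $o(r)$. In both examples, $r$ is a positive integer, the size of the matrices is fixed, $n\to\infty$, and the values of $\varphi\colon G\to W\otimes V$ are chosen independently at random. The number of affine maps is then polynomial in $|G|$, so by Hoeffding's inequality the estimates below hold for all affine $\psi$ at once, with high probability.

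\subsection{Example: the rank}
Let each $\varphi(x)$ be a uniform $r\times r$ matrix. Then $\varphi$ is $(0,r)$-additive. There are at most $p^{r^2/2}$ matrices of rank at most $r/4$. So $\rk(\varphi(x)-\psi(x))\leq r/4$ holds on a set of density at most $2p^{-r^2/2}$.

\subsection{Example: the density}
Fix $s$, and take an integer $N>\max(r,2s)$. Let $\mathcal L$ be an $r$-dimensional subspace of $\F_{p^N}$, viewed as a space of $N\times N$ matrices whose non-zero members are invertible. Let each $\varphi(x)$ be uniform in $\mathcal L$. The graph of $\varphi$ has density $p^{-r}$ in $G\times\mathcal L$, so $\varphi$ is $(r,0)$-additive. A given matrix is within rank $s$ of at most one member of $\mathcal L$. So $\rk(\varphi(x)-\psi(x))\leq s$ holds on a set of density at most $2p^{-r}$.

\section{Higher norms and final comments}\label{sec:final}

The constant function $f=\delta$ shows that the bound in Theorem~\ref{thm:intro U4} is optimal apart from the exponent. We have made no attempt to estimate this exponent, and our proof does not make it uniform in $p$.

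The polynomial inverse conjecture for $k\geq5$ is not settled here. The corresponding algebraic problem concerns multilinear forms $M$, with the analytic rank $-\log\E\,\omega^M$ in place of the rank.

\begin{question}
Does Theorem~\ref{thm:intro rank} hold for maps whose values are multilinear forms in a fixed number of variables, with rank replaced by analytic rank?
\end{question}

Lemma~\ref{lem:purify} and Proposition~\ref{prop:density} use only that rank is subadditive, is invariant under non-zero scalars, and measures the probability that a random vector is killed. Analytic rank has the corresponding properties. What is missing is an analogue of Proposition~\ref{prop:rank}, whose proof depends on the existence of row and column spaces.

\end{document}
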